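\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\C{{\mathbb C}}\def\D{{\mathbb D}}\def\so{{\mathbb S}^1}
\def\ve{\varepsilon}\def\s{\sigma}\def\ka{\kappa}
\def\ind{\operatorname{ind}}\def\Arg{\operatorname{Arg}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\slope{\operatorname{slope}}\def\sep{\operatorname{sep}}

\title{Existence of Ginzburg-Landau critical points at all the quantized
energy levels between $d$ and $d^2$ in planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $g$ be a unimodular Dirichlet datum of degree $d\ge1$ on the boundary of a
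smooth planar domain $\Omega$. We prove that, for small $\ve$, the energy
$E_\ve(u)=\frac12\int_\Omega|\nabla u|^2+\frac1{4\ve^2}\int_\Omega(1-|u|^2)^2$
has at least $d(d+1)/2$ critical points with trace $g$. The count previously
known for general data was $d+1$, when $d\ge2$. More precisely, for each
$N=d,d+2,\ldots,d^2$ we obtain critical points of energy
$(\pi N+o(1))|\log\ve|$. No symmetry or nondegeneracy is assumed, and the list
of levels is optimal.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\C$ be open, bounded, connected and smooth. Let
$g:\partial\Omega\to\so$ be a smooth map whose total degree on the oriented
boundary is $d\ge1$. (Negative degrees reduce to positive ones by conjugation.)
We are concerned with the critical points of
\[
E_\ve(u)=\frac12\int_\Omega|\nabla u|^2+\frac1{4\ve^2}\int_\Omega(1-|u|^2)^2
\]
in $H^1_g(\Omega;\C)$, that is, with the solutions of
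\begin{equation}\label{GL}
-\Delta u=\ve^{-2}u(1-|u|^2)\ \text{ in }\Omega,\qquad u=g\ \text{ on }\partial\Omega.
\end{equation}
We ask how many solutions there are when $\ve$ is small, and which energies
they have.

Bethuel, Brezis and H\'elein \cite{BBH} proved that, in a starshaped domain,
solutions develop finitely many vortices as $\ve\to0$. Their degrees $d_j$ add
up to $d$, and their positions form a critical point of a renormalized energy
$W$. By the work of Comte and Mironescu \cite{CM1,CM2}, the energy behaves like
$\pi N|\log\ve|$, where $N=\sum d_j^2\in\{d,d+2,\ldots\}$. We call $N$ the
\emph{level}. Minimizers have level $d$. Solutions with vortices of degrees
$\pm1$ can be built near suitable critical points of $W$ \cite{Lin,LL,PR,DKM},
but such points have to be found first. Multiple vortices are harder to treat
in this way: nondegeneracy of the radial profiles of degrees two and three is
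recent \cite{DLMWY}, and nonradial profiles exist \cite{CLWY}. For
\emph{arbitrary} data, existence has come from topology. When $\Omega$ is
simply connected and $d\ge2$, Almeida and Bethuel \cite{AB2} found three
solutions, and Zhou and Zhou \cite{ZZ} found $d+1$. Both proofs rest on the
topology of the lowest level, which is that of $d$ distinct points in $\Omega$.
Almeida and Bethuel expected many more solutions, at higher energies where
vortices of opposite signs come into play; see \cite{AB2} and Bethuel's address
\cite{B}. They obtained further solutions in the disc with $g(z)=z^d$, by means
of an $\so$-index \cite{AB1}. To our knowledge, $d+1$ has remained the best
general count.

We confirm this expectation, and we determine exactly which levels are present
for all data of degree $d$.

\begin{theorem}\label{main}
Let $0<\eta<1$. For small $\ve$, the following hold.
\begin{itemize}
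\item[(i)] For every $N\in\{d,d+2,\ldots,d^2\}$, problem \eqref{GL} has a
solution $u$ such that
\[
\left|\frac{E_\ve(u)}{\pi|\log\ve|}-N\right|\le\eta.
\]
\item[(ii)] For $N=d$, there are at least $d$ such solutions.
\end{itemize}
In particular, \eqref{GL} has at least $d(d+1)/2$ solutions.
\end{theorem}

The main point is (i). Part (ii) is the category argument of \cite{AB2,ZZ},
which we adapt to domains with holes.

\begin{corollary}\label{cor}
Assume that $\Omega$ is strictly starshaped.
\begin{itemize}
\item[(i)] For every $N\in\{d,d+2,\ldots,d^2\}$, some sequence of solutions
converges to a vortex configuration which is critical for $W$ and satisfies
$\sum d_j^2=N$.
\item[(ii)] If $d\ge3$, at least $d-2$ of these configurations contain vortices
of both signs.
\item[(iii)] If $\Omega$ is the unit disc and $g(z)=z^d$, then no other level
occurs.
\end{itemize}
\end{corollary}

Our strategy has some resemblance to the work of Lamy and Mironescu \cite{LM} on the
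semi-stiff problem. They transport the problem onto the unit disc, where the
shape of the domain and the phase of the datum only add finite terms to the
energy. They study the limiting vortex problem, with the radial configuration
as a reference. They return to $\ve>0$ through the Leray-Schauder degree, which
is insensitive to small errors. We use a cohomological
invariant which is insensitive to errors of size $o(|\log\ve|)$. At this
precision, \emph{every} pair $(\Omega,g)$ is a perturbation of the radial
configuration.

Here is an informal account of the radial case. Rotations act on the sublevel
sets of $E_\ve$, and we want their Fadell-Rabinowitz index \cite{FR} to
increase at each level. A sphere of polynomials in $z$ and $\bar z$ shows that
the index is at least $d(d-1)/2$ just below the level $d^2$. This is also the
number of levels below $d^2$. So each of them contributes, provided none
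contributes more than one. Now the product
\begin{equation}\label{prod}
\prod_{j\ne l}(a_j-a_l)^{d_jd_l}
\end{equation}
does not vanish, and has degree $d^2-N\ne0$ on configurations of level
$N<d^2$. If it were continuous, it would bound the contribution of this level
by one. Continuity fails when a cluster with $(\sum d_j)^2=\sum d_j^2$
collapses; such balanced clusters are familiar from \cite{CM1,Se}. We show that
only finitely many arguments of the product \eqref{prod} inside a balanced
cluster are visible in cohomology. A suitable power of \eqref{prod} brings all
of them close to zero, and this restores enough continuity.

The paper is organized as follows. Section \ref{sconf} introduces the finite
dimensional model. Its index is bounded from above in Section \ref{sup}, which
is the core of the proof, and from below in Section \ref{slow}. In Section
\ref{sdisc} we pass to $E_\ve$ in the disc. The two parts of Theorem \ref{main}
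are proved in Sections \ref{strans} and \ref{sbottom}, and Corollary \ref{cor}
in Section \ref{sopt}. A standard estimate for Jacobians is proved in the
Appendix.

\subsection*{Notation}
\begin{enumerate}
\item $\D_r$ is the open disc of center $0$ and radius $r$, and $\D=\D_1$.
\item $L=|\log\ve|$ and $M=d(d-1)/2$. Thus $d^2=d+2M$.
\item $\Arg$ is the argument with values in $(-\pi,\pi]$.
\item If $\mu$ is a signed measure on $\overline\D$ with
$\mu(\overline\D)=0$, then $\|\mu\|$ is the supremum of $\int\zeta\,d\mu$ over
the $1$-Lipschitz functions $\zeta$.
\item ``Invariant'' and ``equivariant'' refer to the group $\so$, which acts by
rotation on points, on collections of points and on measures.
\end{enumerate}

\tableofcontents

\section{Vortex configurations and their index}\label{sconf}

We use \v Cech cohomology with rational coefficients; for open subsets of
Hilbert spaces it may be replaced by singular cohomology. For a metrizable
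$\so$-space $A$, set $H^*_{\so}(A)=H^*((A\times{\mathbb S}^\infty)/\so)$, and
let $e\in H^2_{\so}(A)$ be the Euler class of the circle bundle
$A\times{\mathbb S}^\infty$. The index $\ind A$ is the least $k\ge0$ such that
$e^k=0$, and is infinite if there is no such $k$. For an invariant pair
$(A,B)$ we have the exact Gysin sequence
\begin{equation}\label{gysin}
H^{k-2}_{\so}(A,B)\xrightarrow{\ \cup e\ }H^k_{\so}(A,B)\longrightarrow H^k(A,B).
\end{equation}
We will use four standard facts. For the first three, see \cite{FR}. The last
one follows from \eqref{gysin} by induction on $k$.
\begin{itemize}
\item[(I1)] If there is a continuous equivariant map $A\to A'$, then
$\ind A\le\ind A'$.
\item[(I2)] A sphere in $\C^m$, under a unitary action with nonzero weights,
has index $m$. A space with a fixed point has infinite index.
\item[(I3)] Let $B\subset A$ be compact and invariant. If a continuous
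$\Theta:A\setminus B\to\C\setminus\{0\}$ satisfies
$\Theta(\omega a)=\omega^k\Theta(a)$ for some $k\ne0$, then
$\ind A\le\ind B+1$.
\item[(I4)] If $H^*(A,B)=0$, then $\ind A=\ind B$.
\end{itemize}

Let $K\ge d$ have the same parity as $d$, and fix charges
$\nu_1,\ldots,\nu_K\in\{-1,1\}$ of sum $d$. For $a\in\overline\D^K$, set
$\mu_a=\sum\nu_i\delta_{a_i}$. These measures form a compact space
$\mathcal D_K$ for the distance $\|\mu-\mu'\|$. It consists of the integer
combinations of Dirac masses in $\overline\D$ with total charge $d$ and total
variation at most $K$. Labelling the points does not lower the index:

\begin{lemma}\label{lift}
Let $A\subset\mathcal D_K$ be compact and invariant, and let
$\widetilde A=\{a\in\overline\D^K;\,\mu_a\in A\}$. Then
$\ind A\le\ind\widetilde A$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the group of permutations which preserve the charges. A fiber
of $\widetilde A/\Gamma\to A$ records the positions of the pairs which cancel.
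It is a symmetric power of $\overline\D$, hence contractible. The induced map
of the Borel constructions has the same fibers. By the Vietoris-Begle theorem,
$H^*_{\so}(A)\simeq H^*_{\so}(\widetilde A/\Gamma)$. Since $\Gamma$ is finite
and the coefficients are rational, the latter ring injects into
$H^*_{\so}(\widetilde A)$.
\end{proof}

The letters $\s,\tau,\ka$ denote partitions of $\{1,\ldots,K\}$. We write
$|\s|$ for the number of blocks, $i\sim_\s j$ when $i$ and $j$ are in the same
block, and $\s<\tau$ when $\s$ is strictly finer than $\tau$. The level of $\s$
is
\[
n(\s)=\sum_{i\sim_\s j}\nu_i\nu_j=\sum_{B\in\s}\Big(\sum_{i\in B}\nu_i\Big)^2
\in\{d,d+2,\ldots\}.
\]
The partition $\mathbf 1$ with a single block has level $d^2$. We let $P_\s$ be
the orthogonal projection of $\C^K$ which replaces each coordinate by its mean
over its block.

Given $a\in\C^K$ and $s>0$, set
\[
n_s(a)=\sum_{|a_i-a_j|<s}\nu_i\nu_j .
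\]
For $\Lambda\ge2$, we say that $s$ is a \emph{$\Lambda$-gap} of $a$ if no
distance $|a_i-a_j|$ lies in $[s/\Lambda,\Lambda s]$. In that case the relation
$|a_i-a_j|<s$ defines a partition $\s_s(a)$, of level $n_s(a)$. For fixed $a$,
these partitions form a chain. We set
\begin{align*}
U_N&=\{a\in\overline\D^K;\ n_s(a)\le N\text{ for some $2$-gap }s\},\\
C_N(\Lambda)&=\{a\in\overline\D^K;\ n_s(a)\le N\text{ for every $\Lambda$-gap }s\le1\}.
\end{align*}
An upper bound on the energy will place the vortices in $U_N$, whereas test
maps will be built from $C_N(\Lambda)$. The next lemma connects the two sets.

\begin{lemma}\label{straight}
If $A\subset U_N$ is compact and invariant, then there is a continuous
equivariant map $A\to C_N(\Lambda)$ for some $\Lambda\ge2$.
\end{lemma}
\begin{proof}
Let $O_\s$ be the set of the $a$'s which have a $2$-gap $s$ with $\s_s(a)=\s$.
The open invariant sets $O_\s$ with $n(\s)\le N$ cover $A$. Take an invariant
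partition of unity $(t_\s)$ on $A$, with compact supports in these sets, and
let
\[
b=\sum_\s t_\s(a)P_\s a,\qquad \lambda_{ij}=\sum_{\s;\ i\not\sim_\s j}t_\s(a).
\]
If $a\in O_\s$ and $i\not\sim_\s j$, then $P_\s$ moves $a_i$ and $a_j$ by at
most $|a_i-a_j|/4$. Hence
\[
\tfrac12\lambda_{ij}|a_i-a_j|\le|b_i-b_j|\le\tfrac32\lambda_{ij}|a_i-a_j|.
\]
By compactness of the supports, $|a_i-a_j|\ge c>0$ whenever $\lambda_{ij}>0$.
So $\lambda_{ij}/\Lambda\le|b_i-b_j|\le\Lambda\lambda_{ij}$, with $\Lambda$
independent of $a$.

Let $s\le1$ be a $\Lambda$-gap of $b$. Then $|b_i-b_j|<s$ if and only if
$\lambda_{ij}<s$. The partitions with $t_\s(a)>0$ form a chain
$\s_0<\cdots<\s_k$. Therefore $\s_s(b)=\s_h$, where $h\le k$ is the largest
index such that $\sum_{i<h}t_{\s_i}(a)<s$. Thus $n_s(b)\le N$.
\end{proof}

\section{Each level raises the index by at most one}\label{sup}

This section is devoted to the following bound, which does not depend on $K$.

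\begin{proposition}\label{upper}
Let $0\le q<M$. Every compact invariant subset of $U_{d+2q}$ has index at most
$q+1$.
\end{proposition}

Before proving it, we study the products \eqref{prod}. For $\s<\tau$, set
\[
\Delta_{\s\tau}(a)=\prod_{i\sim_\tau j,\ i\not\sim_\s j}
\big((P_\s a)_i-(P_\s a)_j\big)^{\nu_i\nu_j},
\]
where the pairs are ordered. This rational function is homogeneous of degree
$n(\tau)-n(\s)$. It depends only on the orthogonal projection of $a$ onto
$V_{\s\tau}=(P_\s-P_\tau)\C^K$. We call $x\in V_{\s\tau}$ \emph{regular} if
$x_i\ne x_j$ for all the pairs in the product. For such $x$ and for
$v\in V_{\s\tau}$, we let, with the same pairs,
\[
\|v\|_x=\max\frac{|v_i-v_j|}{|x_i-x_j|},\qquad
\slope(x)=\max_{\|v\|_x\le1}\,|d\log\Delta_{\s\tau}(x)\,v|.
\]
Since $v$ has zero mean on the blocks of $\tau$, we have
$|v|\le C|x|\,\|v\|_x$. The next lemma is a variant of the finiteness of
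asymptotic critical values; compare \cite{KOS}.

\begin{lemma}\label{finite}
There is a finite set $\mathcal V_{\s\tau}\subset\C\setminus\{0\}$ with the
following property. If $x^k\in V_{\s\tau}$ are regular and $\slope(x^k)\to0$,
then a subsequence of $\Delta_{\s\tau}(x^k)$ converges to a point of
$\mathcal V_{\s\tau}$.
\end{lemma}
\begin{proof}
We argue by induction on $|\s|-|\tau|$. The choice $v=x^k$ shows that
$\Delta_{\s\tau}$ has degree zero. We may thus assume that $|x^k|=1$ and
$x^k\to x^*$. Define $\ka$ by declaring that $i\sim_\ka j$ when $i\sim_\tau j$
and $x_i^*=x_j^*$. Then $\s\le\ka<\tau$, and $x^*$ is a regular point of
$V_{\ka\tau}$.

For fixed $v\in V_{\ka\tau}$, the norms $\|v\|_{x^k}$ are bounded, and
$d\log\Delta_{\s\tau}(x^k)v\to d\log\Delta_{\ka\tau}(x^*)v$. So
$\Delta_{\ka\tau}(x^*)$ is a nonzero critical value of a rational function, and
there are finitely many of those. If $\ka=\s$, we are done. Otherwise, let
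$y^k=x^k-P_\ka x^k\in V_{\s\ka}$. Then $y^k\to0$ and
\[
\Delta_{\s\tau}(x^k)=\Delta_{\s\ka}(y^k)\big(\Delta_{\ka\tau}(x^*)+o(1)\big).
\]
If $v\in V_{\s\ka}$ and $\|v\|_{y^k}\le1$, then $|v|\le C|y^k|\to0$. Hence
$\|v\|_{x^k}\le1$ for large $k$, and
$d\log\Delta_{\s\tau}(x^k)v=d\log\Delta_{\s\ka}(y^k)v+o(1)$ uniformly in $v$.
So $\slope(y^k)\to0$, and the induction hypothesis applies.
\end{proof}

Set $\theta_k=(2K)^{-k}$. By Dirichlet's simultaneous approximation theorem,
there is an integer $m\ge1$ such that $|\Arg(z^m)|\le\theta_K/2$ for all the
elements $z$ of all the sets $\mathcal V_{\s\tau}$. We fix $m$ and write
\[
\alpha_{\s\tau}=|\Arg(\Delta_{\s\tau}^m)|.
\]
Lemma \ref{finite} yields $c_0>0$ such that, for all $\s<\tau$ and all regular
$x\in V_{\s\tau}$,
\begin{equation}\label{slope}
\alpha_{\s\tau}(x)\ge\theta_K\ \Longrightarrow\ \slope(x)\ge c_0.
\end{equation}

\begin{proof}[Proof of Proposition \ref{upper}]
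By Lemma \ref{straight} and (I1), we may assume that our set lies in
$C_{d+2q}(\Lambda)$. Below, $\delta>0$ is small depending on $K$, $d$ and
$\Lambda$. The constants in $O(\delta)$ depend only on $K$ and $d$.

\medskip\noindent
{\it Step 1.} A decomposition of $\C^K$.\\
Set $f_\s(a)=|a-P_\s a|^2-\delta^{2|\s|}$. We say that $\s$ is \emph{active} at
$a$ if $f_\s(a)=\min_\tau f_\tau(a)$. We say that $\s$ is \emph{tight} at $a$
if
\begin{equation}\label{tight}
|a-P_\s a|\le\delta^{|\s|},\qquad
|(P_\s a)_i-(P_\s a)_j|\ge\delta^{|\s|-1}/K\quad\text{for }i\not\sim_\s j.
\end{equation}
Active partitions are tight. Indeed, comparison with the partition into
singletons gives $f_\s(a)<0$. If $\ka$ is obtained by merging the blocks of $i$
and $j$, then $f_\ka(a)\ge f_\s(a)$ gives
\begin{equation}\label{merge}
K|(P_\s a)_i-(P_\s a)_j|^2\ge|P_\s a-P_\ka a|^2\ge\delta^{2|\s|-2}(1-\delta^2).
\end{equation}
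If $\s$ is tight at $a$, then $s=\delta^{|\s|-1/2}$ is a $\Lambda$-gap and
$\s=\s_s(a)$. In particular, the tight partitions form a chain. Moreover, if
$\s<\ka<\tau$ and if $\s$ and $\ka$ are tight at $a$, then \eqref{tight}
implies
\begin{equation}\label{factor}
\Delta_{\s\tau}(a)=\Delta_{\s\ka}(a)\,\Delta_{\ka\tau}(a)\,(1+O(\delta)).
\end{equation}

Consider the compact invariant sets
\[
B_N=\{a\in\C^K;\ |a|^2\le K\text{ and some partition active at $a$ has level}\le N\}.
\]
We have $C_N(\Lambda)\subset B_N$ and $B_{d-2}=\emptyset$. So it suffices to
prove that
\begin{equation}\label{jump}
\ind B_N\le\ind B_{N-2}+1\qquad\text{for }N=d,d+2,\ldots,d^2-2.
\end{equation}
We fix such an $N$. The \emph{chain of $a$} is the list $\s_0<\cdots<\s_k$ of
the partitions of level exactly $N$ which are active at $a$. Note that $k<K$.
Let $Z$ be the set of the points $a\in B_N$ whose chain satisfies $k\ge1$ and
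\begin{equation}\label{bad}
\alpha_{\s_i\s_{i+1}}(a)\ge\theta_k\quad\text{for some }i<k.
\end{equation}
The set $Z$ is invariant, since $\Delta_{\s_i\s_{i+1}}$ has degree zero. It is
also closed. Indeed, let $a$ be a limit of points of $Z$ having the same chain
and the same $i$. These partitions are still active at $a$, and \eqref{bad}
holds at $a$. If the chain of $a$ is longer, then by \eqref{factor} one of its
consecutive pairs has $\alpha\ge(\theta_k-O(\delta))/K\ge\theta_{k+1}$. In both
cases, $a\in Z$.

\medskip\noindent
{\it Step 2.} We have $\ind B_N\le\ind(B_{N-2}\cup Z)+1$.\\
Let $a\in G:=B_N\setminus(B_{N-2}\cup Z)$. Its chain is nonempty and does not
contain $\mathbf1$. If $\s$ and $\tau$ belong to it, then \eqref{factor} and
the failure of \eqref{bad} give
\[
\big|\Arg\big(\Delta_{\s\mathbf1}^m/\Delta_{\tau\mathbf1}^m\big)(a)\big|
\le K\theta_1+O(\delta)<1.
\]
On some invariant neighborhood $G_a$ of $a$ in $G$, these arguments remain
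smaller than $1$ in modulus, and no new partition becomes active. Pick $\s(a)$
in the chain of $a$. Let $(\varphi_a)$ be a locally finite invariant partition
of unity subordinate to $(G_a)$, and set
$\Theta=\sum_a\varphi_a\Delta^m_{\s(a)\mathbf1}$. At any point of $G$, and for
any $\tau$ in the chain of that point, $\Theta/\Delta^m_{\tau\mathbf1}$ has
positive real part. So $\Theta$ does not vanish. It has weight
$m(d^2-N)\ne0$, and (I3) applies.

In view of (I4), inequality \eqref{jump} will follow from
\begin{equation}\label{vanish}
H^*(B_{N-2}\cup Z,B_{N-2})=H^*_c(Z\setminus B_{N-2})=0,
\end{equation}
where $H^*_c$ is cohomology with compact supports. The group action plays no
role in the rest of the proof.

\medskip\noindent
{\it Step 3.} Reduction of \eqref{vanish} to a single fiber.\\
Split $Z\setminus B_{N-2}$ into finitely many pieces, according to the chain
and to the least $i$ satisfying \eqref{bad}. Order the pieces by decreasing
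length of the chain, and then by increasing $i$. The union of any initial
segment is closed in $Z\setminus B_{N-2}$. By the long exact sequences for
$H_c^*$, it suffices to treat one piece.

Fix a piece, and write $\s=\s_i$, $\tau=\s_{i+1}$, $V=V_{\s\tau}$ and
$\Delta=\Delta_{\s\tau}$. Decompose $a=y+x$, with $x\in V$ and $y\perp V$, and
consider on our piece the continuous map
$a\mapsto(y,\Delta(x)/|\Delta(x)|)$. We recall a consequence of proper base
change and of the Leray spectral sequence \cite[Sections 2.5--2.6]{KS}: if all
the fibers of a continuous map between locally compact Hausdorff spaces have
$H_c^*=0$, then so does its source. We may therefore restrict attention to a
nonempty fiber, over some $(y,\phi)$.

For $x\in V$ and $\s<\ka\le\tau$, let
\[
h_\ka(x)=f_\ka(y+x)-f_\s(y+x)=|x-P_\ka x|^2-\delta^{2|\ka|}+\delta^{2|\s|}.
\]
Define
\begin{align*}
F&=\{x\in V;\ h_\tau(x)=0,\ h_\ka(x)\ge0\text{ for }\s<\ka<\tau,\
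\Delta(x)/|\Delta(x)|=\phi\},\\
F_-&=\{x\in F;\ h_\ka(x)=0\text{ for some }\s<\ka<\tau\text{ with }n(\ka)\le N\}.
\end{align*}
By \eqref{merge}, the conditions on the $h_\ka$'s force $x$ to be regular. Thus
$F$ and $F_-$ are compact.

We claim that the fiber is $y+(F\setminus F_-)$. It is contained in this set,
because $\s$ and $\tau$ are consecutive in the chain and the fiber avoids
$B_{N-2}$. Conversely, let $a$ be a point of the fiber, let $x\in F$, and set
$a'=y+x$. The condition $h_\tau=0$ prescribes $|x|$. Therefore $|a'|=|a|$, and
$f_\ka(a')=f_\ka(a)$ whenever $\ka\le\s$ or $\ka\ge\tau$. Since
$P_\tau a'=P_\tau a$, the partition $\tau$ is tight at $a'$. So is $\s$: two of
its blocks are separated by \eqref{merge} if they lie in the same block of
$\tau$, and by the tightness of $\tau$ otherwise. Hence every partition active
at $a'$ is comparable with both $\s$ and $\tau$. It follows that the partitions
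active at $a'$ are exactly:
\begin{itemize}
\item those active at $a$ which satisfy $\ka\le\s$ or $\ka\ge\tau$;
\item those which satisfy $\s<\ka<\tau$ and $h_\ka(x)=0$.
\end{itemize}
If $x\notin F_-$, then $a'\notin B_{N-2}$, and $a'$ has the same chain and the
same values $\alpha_{\s_j\s_{j+1}}$ as $a$. This proves the claim.

It remains to show that $H^*(F,F_-)=0$. We will increase $|\Delta|$ while
keeping its argument fixed, as in Milnor's fibration theorem \cite{Mi}. Set
$\eta_\ka=1$ if $n(\ka)>N$, and $\eta_\ka=-1$ otherwise.

\medskip\noindent
{\it Step 4.} For each $x\in F$ there is $v\in V$ such that
\begin{equation}\label{field}
d\log\Delta(x)v\in(0,\infty),\qquad dh_\tau(x)v=0,\qquad
\eta_\ka\,dh_\ka(x)v>0,
\end{equation}
the last inequality being required for all $\s<\ka<\tau$ with $h_\ka(x)=0$.

By Step 3, these partitions are active at $y+x$. Together with $\s$ and $\tau$
they form a chain $\s=\ka_0<\ka_1<\cdots<\ka_{l+1}=\tau$ of tight partitions.
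Write $V_j=V_{\ka_j\ka_{j+1}}$, $\Delta_j=\Delta_{\ka_j\ka_{j+1}}$ and
$x=x^0+\cdots+x^l$, with $x^j\in V_j$. This decomposition is orthogonal, and
$|x^j|^2=\delta^{2|\ka_{j+1}|}-\delta^{2|\ka_j|}$. In particular,
$|x^{j-1}|\le2\delta|x^j|$. We first check that
\begin{equation}\label{deriv}
d\log\Delta(x)v=d\log\Delta_j(x^j)v+O(\delta)\qquad
\text{if }v\in V_j\text{ and }\|v\|_{x^j}\le1.
\end{equation}
The left-hand side is the sum of the terms $\nu_p\nu_r(v_p-v_r)/(x_p-x_r)$.
Consider a pair $(p,r)$ which is joined by $\ka_{t+1}$ but not by $\ka_t$. By
tightness of $\ka_t$,
\[
x_p-x_r=(x^t_p-x^t_r)(1+O(\delta)),\qquad|x^t_p-x^t_r|\ge\delta^{|\ka_t|-1}/K.
\]
If $t<j$, the term vanishes. The terms with $t=j$ give
$d\log\Delta_j(x^j)v+O(\delta)$. If $t>j$, then
$|v|\le C|x^j|\le C\delta^{|\ka_t|}$, and the term is $O(\delta)$. This proves
\eqref{deriv}.

For $1\le j\le l$, let
\[
w_j=x^{j-1}-\frac{|x^{j-1}|^2}{|x^j|^2}\,x^j.
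\]
We have $dh_{\ka_t}(x)v=2\Re\langle v,x^0+\cdots+x^{t-1}\rangle$. Hence, for
$z\in\C$ and $1\le t\le l+1$,
\begin{equation}\label{wj}
dh_{\ka_t}(x)(zw_j)=
\begin{cases}2|x^{j-1}|^2\Re z&\text{if }t=j,\\0&\text{if }t\ne j.\end{cases}
\end{equation}
By \eqref{deriv} and homogeneity,
$d\log\Delta(x)w_j=n(\ka_j)-n(\ka_{j-1})+O(\delta)$. We now choose a vector
$v_0$ such that $d\log\Delta(x)v_0=1$.

\smallskip\noindent
\emph{Case 1.} Some $\ka_j$ has level different from $N$.\\
Take the least such $j$, so that $1\le j\le l$ and $n(\ka_{j-1})=N$. Set
$v_0=w_j/(d\log\Delta(x)w_j)$. By \eqref{wj}, we have
$\eta_{\ka_j}dh_{\ka_j}(x)v_0>0$, while $dh_{\ka_t}(x)$ vanishes on $\C v_0$
for $t\ne j$.

\smallskip\noindent
\emph{Case 2.} All the $\ka_j$'s have level $N$.\\
Then each $\Delta_j$ has degree zero. Since $\alpha_{\s\tau}(x)\ge\theta_k$,
formula \eqref{factor} gives some $j$ with
$\alpha_{\ka_j\ka_{j+1}}(x^j)\ge\theta_{k+1}\ge\theta_K$. By \eqref{slope},
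there is $w\in V_j$ with $\|w\|_{x^j}\le1$ and
$|d\log\Delta_j(x^j)w|\ge c_0$. Subtract from $w$ its orthogonal projection
onto $\C x^j$. This does not change the derivative, and the new vector $w'$
satisfies $\|w'\|_{x^j}\le C$. By \eqref{deriv}, $d\log\Delta(x)w'\ne0$. Set
$v_0=w'/(d\log\Delta(x)w')$. All the $dh_{\ka_t}(x)$ vanish on $\C v_0$.

\smallskip
In both cases, let $v_1=\sum_{j=1}^l\eta_{\ka_j}w_j$ and
$b=\Im(d\log\Delta(x)v_1)$. By \eqref{wj}, the vector $v=v_0+s(v_1-\imath bv_0)$
satisfies \eqref{field} for small $s>0$.

\medskip\noindent
{\it Step 5.} Conclusion.\\
At $x\in F$, the forms $dh_\tau$ and $\Im d\log\Delta$ are independent, as one
sees by evaluating them on $x$ and on $\imath v_0$. So
$\Sigma=\{h_\tau=0,\ \Delta/|\Delta|=\phi\}$ is a smooth manifold near $F$, and
the vectors of Step 4 are tangent to it. On tangent vectors, the conditions
\eqref{field} are open and convex. A partition of unity thus gives a smooth
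vector field on a neighborhood of $F$ in $\Sigma$ which satisfies
\eqref{field} at each point of $F$.

Along its flow, $\log|\Delta|$ increases at a rate bounded from below on $F$.
Hence each orbit leaves $F$ within a bounded time. An orbit starting in $F$
stays in $F$ until it meets $F_-$, since the field points inward on all the
other faces. When it meets $F_-$, one of the $h_\ka$'s crosses zero with
negative derivative. As $F_-$ is closed, the time needed to reach it is
continuous. Therefore $F_-$ is a deformation retract of $F$. This proves
\eqref{vanish}, and the proposition.
\end{proof}

\section{Polynomial vortices have the largest possible index}\label{slow}

We now show that Proposition \ref{upper} is sharp.

\begin{proposition}\label{lower}
Let $0\le q<M$ and $K=d^2$. Then $U_{d+2q}$ contains a compact invariant set of
index at least $q+1$.
\end{proposition}

We count zeros by B\'ezout's theorem, as Wilmshurst \cite{W} did for harmonic
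polynomials. The bound on the multiplicity in Step 1 is the planar case of an
inequality of Eisenbud and Levine \cite{EL}.

\begin{proof}
For $c=(c_{ij})_{i+j\le d-2}\in\C^M$, set
\[
f(z,w)=z^d+\sum c_{ij}z^iw^j,\qquad f^*(z,w)=w^d+\sum\bar c_{ij}w^iz^j,\qquad
p_c(z)=f(z,\bar z).
\]
We let $\so$ act by $p_{\omega\cdot c}(z)=\omega^dp_c(\bar\omega z)$. The
weights $d-i+j$ are nonzero. Let $S$ be a sphere centered at the origin of
$\C^M$, so small that the zeros of $p_c$ lie in $\D$ for $c\in S$. Then
$\ind S=M$.

The leading monomials of $f$ and $f^*$ are $z^d$ and $w^d$. So the algebra
$\mathcal A=\C[z,w]/(f,f^*)$ has the basis $z^iw^j$, $0\le i,j<d$. The system
$f=f^*=0$ has $d^2$ solutions $(z_l,w_l)$, counted with multiplicity. They are
the joint eigenvalues of the multiplications by $z$ and $w$ on $\mathcal A$,
and thus depend continuously on $c$ as an unordered list. This list is
invariant under $(z,w)\mapsto(\bar w,\bar z)$. We call a solution \emph{real}
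if $w=\bar z$. The real solutions correspond to the zeros of $p_c$.

\medskip\noindent
{\it Step 1.} At a zero of $p_c$ of local degree $D$, both $\Re p_c$ and
$\Im p_c$ vanish to order at least $|D|$, and the multiplicity is at least
$D^2$.\\
Indeed, each of these two real polynomials has at least $2|D|$ zeros on every
small circle around the point. A real polynomial which vanishes to order
exactly $k$ has at most $2k$ such zeros, by Hurwitz's theorem applied after
rescaling. Finally, the intersection multiplicity of two complex plane curves
is at least the product of their orders.

\medskip\noindent
{\it Step 2.} If $c\ne0$, then some solution is not real.\\
The sum $\sum z_lw_l$ is the trace of the multiplication by $zw$ on
$\mathcal A$. We claim that all the diagonal entries vanish, i.e., that
$z^iw^j$ does not occur in the reduction of $z^{i+1}w^{j+1}$. Each reduction by
$f$ or $f^*$ lowers the total degree by at least two. If $i,j\le d-2$, there is
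nothing to reduce. If $i=d-1$ and $j\le d-2$, the first reduction leaves
monomials of degree at most $i+j$ in which the exponent of $z$ is at most
$d-2$, and any further reduction makes the degree too small. The case $j=d-1$,
$i\le d-2$ is symmetric. If $i=j=d-1$, reducing both $z^d$ and $w^d$ leaves
degree at most $2d-4<i+j$.

Thus $\sum z_lw_l=0$. If all the solutions are real, this reads
$\sum|z_l|^2=0$. Then the origin is the only zero of $p_c$, and has degree $d$.
By Step 1, $c=0$.

\medskip\noindent
{\it Step 3.} Conclusion.\\
Let $T_k(c)$ be the $k$th elementary symmetric function of the numbers
$z_l-\bar w_l$. It is continuous, and $T_k(\omega\cdot c)=\omega^kT_k(c)$. The
nonreal solutions come in pairs. Let $2j(c)$ be their number. For $c\in S$ we
have $j(c)\ge1$ and $T_{2j(c)}(c)\ne0$. Set
\[
S_q=\{c\in S;\ T_{2k}(c)=0\text{ for }1\le k\le M-q-1\}.
\]
Applying (I3) $M-q-1$ times, we find that $\ind S_q\ge q+1$. On $S_q$ we have
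$j(c)\ge M-q$. So at most $d^2-2(M-q)=d+2q$ solutions are real.

Let $\mu(c)=\sum D_b\delta_b$, where $b$ runs over the zeros of $p_c$ and $D_b$
is the local degree. By Step 1, $\mu(c)\in\mathcal D_K$ and
$\sum D_b^2\le d+2q$ for $c\in S_q$. The map $c\mapsto\mu(c)$ is equivariant.
It is continuous, by stability of the degree and since the total variation is
bounded. If $\mu_a=\mu(c)$, then every small $s$ is a $2$-gap of $a$, with
$n_s(a)=\sum D_b^2$. Hence $a\in U_{d+2q}$. We conclude by (I1) and Lemma
\ref{lift}, applied to $A=\mu(S_q)$.
\end{proof}

\section{The index of the sublevel sets in the unit disc}\label{sdisc}

In this section, $\Omega=\D$ and $g(z)=z^d$. We set $X=H^1_g(\D;\C)$ and
\[
X^\lambda=\{u\in X;\ E_\ve(u)<\pi\lambda L\}.
\]
These open sets are invariant under
$(\omega\cdot u)(z)=\omega^du(\bar\omega z)$. When needed, we extend $u\in X$
outside $\D$ by
\[
u_0(z)=(z/|z|)^d.
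\]
The measure $Ju=\pi^{-1}\det\nabla u$ has total charge $d$, and depends
continuously and equivariantly on $u$.

\begin{theorem}\label{index}
Let $-1\le q<M$ and $d+2q<\lambda<d+2q+2$. Then $\ind X^\lambda=q+1$ for small
$\ve$. If $\lambda>d^2$, then $\ind X^\lambda=\infty$ for small $\ve$.
\end{theorem}

We first compare $E_\ve$ with the function $n_s$. For $0<r<1/2$ and
$a\in\overline\D^K$, let
\[
\ell_r(z)=\log^+\frac1{\max(|z|,r)},\qquad\zeta=\sum_i\nu_i\ell_r(\cdot-a_i),
\]
and
\begin{equation}\label{Q}
Q_r(a)=\int\zeta\,d\mu_a=\sum_{i,j}\nu_i\nu_j\ell_r(a_i-a_j)
=\int_r^1n_s(a)\,\frac{ds}s.
\end{equation}
The distribution $-\Delta\ell_r/(2\pi)$ is the difference of the uniform
probability measures on the circles of radii $r$ and $1$. The mean of $\ell_r$
on a circle of radius $r$ differs by at most $1$ from its value at the center,
and its means on circles of radius $1$ are bounded. Therefore
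\begin{equation}\label{zeta}
\int_\C|\nabla\zeta|^2=2\pi Q_r(a)+O(1),
\end{equation}
uniformly in $a$ and $r$. We also note that $|n_s|\le K^2$, and that the
numbers $s$ which are not $\Lambda$-gaps have $ds/s$-measure at most
$2K^2\log\Lambda$. Their contribution to \eqref{Q} is thus bounded.

\begin{lemma}\label{test}
There is a continuous equivariant map $\overline\D^K\ni a\mapsto u^a\in X$ such
that $E_\ve(u^a)\le\pi Q_\ve(a)+C(K)$.
\end{lemma}
\begin{proof}
Let $\chi_i(z)$ be $z/\max(1,|z|)$ if $\nu_i=1$, and its conjugate if
$\nu_i=-1$. On $\D_2$, set $v=\prod_i\chi_i((z-a_i)/\ve)$. For
$2\le|z|\le3$, set
\[
v=u_0\exp\Big(\imath(3-|z|)\sum_i\nu_i\Arg(1-a_i/z)\Big).
\]
The annulus and the discs $|z-a_i|<\ve$ carry bounded energy. Elsewhere,
$|v|=1$ and $|\nabla v|=|\nabla\sum\nu_i\log|z-a_i||\le|\nabla\zeta|+K$, where
$r=\ve$. Since $\nabla\zeta$ is bounded in $L^1$, formula \eqref{zeta} shows
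that $u^a(z)=v(3z)$ has the required properties.
\end{proof}

\begin{lemma}\label{gap}
Fix $K$, $\Lambda\ge2$, $C_0>0$, $\gamma\in(0,1)$,
$N\in\{d-2,d,d+2,\ldots\}$ and $\lambda<\gamma(N+2)$. Let $\ve$ be small. If
$u\in X^\lambda$ and $a\in\overline\D^K$ satisfy
$\|Ju-\mu_a\|\le C_0\ve^\gamma$, then $a$ has a $\Lambda$-gap
$s\in[\ve^\gamma,1]$ such that $n_s(a)\le N$.
\end{lemma}
\begin{proof}
Take $r=\ve^\gamma$. Then $\zeta$ is $(K/r)$-Lipschitz and vanishes outside
$\D_2$. We have $2\det\nabla u=\operatorname{curl}\Im(\bar u\nabla u)$ and
\begin{equation}\label{mm}
\int\big|1-|u|^2\big|\,|\nabla u|\le C\ve L.
\end{equation}
Using $|u|\le1+|1-|u|^2|$ and \eqref{zeta}, we obtain
\begin{align*}
\pi Q_r(a)&\le\int\zeta\det\nabla u+C
\le\frac12\int_{\D_2}|u||\nabla u||\nabla\zeta|+C\\
&\le\frac14\int_{\D_2}|\nabla u|^2+\frac14\int|\nabla\zeta|^2+C
\le\frac12E_\ve(u)+\frac\pi2Q_r(a)+C.
\end{align*}
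Hence $Q_r(a)\le\lambda L+C$. If the conclusion fails, then by parity
$n_s(a)\ge N+2$ at every $\Lambda$-gap in $[r,1]$. By \eqref{Q},
$Q_r(a)\ge\gamma(N+2)L-C$, which is a contradiction for small $\ve$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{index}]
{\it Step 1.} Lower bounds.\\
Let $q\ge0$ and $N=d+2q$. By Proposition \ref{lower} and Lemma \ref{straight},
some $C_N(\Lambda)$ contains a compact invariant set of index at least $q+1$.
On this set, $Q_\ve\le NL+C$ by \eqref{Q}. Lemma \ref{test} maps it into
$X^\lambda$ for small $\ve$. If $\lambda>d^2$, then $X^\lambda$ contains the
fixed point $u^a$ with $a=0$.

\medskip\noindent
{\it Step 2.} Upper bound.\\
Let $N=d+2q$, and choose $\gamma\in(0,1)$ with $\lambda<\gamma(N+2)$. By Lemma
\ref{jac} in the Appendix, for each $u\in X^\lambda$ the measure $Ju$ is within
$\ve^\gamma$ of $\mathcal D_{K_0}$, where $K_0$ does not depend on $\ve$. If
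$q=-1$, Lemma \ref{gap} shows that $X^\lambda$ is empty, since all the
partitions have level at least $d$.

Let $q\ge0$, and assume that $e^{q+1}\ne0$ on $X^\lambda$. This class is
nonzero on some singular cycle. Pulling back the circle bundle, we obtain a
finite simplicial complex $P$ of dimension $2q+2$, a principal $\so$-bundle
$\widehat P\to P$ with $\ind\widehat P\ge q+2$, and a continuous equivariant
map $u:\widehat P\to X^\lambda$. We claim that there is a continuous
equivariant map $\mu:\widehat P\to\mathcal D_K$ such that
\begin{equation}\label{select}
\|Ju(p)-\mu(p)\|\le C_0\ve^\gamma\qquad\text{for all }p\in\widehat P,
\end{equation}
where $K$ and $C_0$ depend only on $K_0$ and $q$. Granted this, let
$A=\mu(\widehat P)$. Lemma \ref{gap} gives $\widetilde A\subset U_N$. By Lemma
\ref{lift} and Proposition \ref{upper},
$\ind\widehat P\le\ind A\le\ind\widetilde A\le q+1$, a contradiction.

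\medskip\noindent
{\it Step 3.} Proof of the claim.\\
Subdivide $P$ so that, over each closed simplex, the bundle has a section along
which $Ju$ oscillates by at most $\ve^\gamma$. The action being free, it
suffices to define $\mu$ along these sections, by induction over the skeleta.
Over the vertices, we use Lemma \ref{jac}.

Suppose that $\mu$ is defined over the $(k-1)$-skeleton, with values in
$\mathcal D_{K'}$ and with error $C'\ve^\gamma$. Identify a $k$-simplex with
the image of its section, and view it as the cone
$\{tp;\ 0\le t\le1\}$ over its boundary. Choose $\mu_0\in\mathcal D_{K_0}$
within $\ve^\gamma$ of the value of $Ju$ at the apex, and set
\[
\mu(tp)=\mu_0+(m_t)_\#(\mu(p)-\mu_0),\qquad\text{where }m_t(z)=tz.
\]
Since $\mu(p)-\mu_0$ has total charge zero, the last term has norm at most
$t\|\mu(p)-\mu_0\|\le t(C'+2)\ve^\gamma$. We obtain a continuous extension,
with values in $\mathcal D_{K'+2K_0}$ and error $(C'+4)\ve^\gamma$. After
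$2q+2$ steps, we reach \eqref{select}.
\end{proof}

\section{Transport onto the unit disc and existence of critical points}
\label{strans}

We return to an arbitrary pair $(\Omega,g)$. Translating and dilating $\Omega$
only multiplies $\ve$ by a constant. We may thus assume that
$\overline\D_\rho\subset\Omega$ and $\overline\Omega\subset\D$, for some
$\rho>0$. The map $g\bar u_0$ has total degree zero on $\partial\Omega$, so it
has a smooth extension $w:\overline\Omega\to\so$. Let $Y=H^1_g(\Omega;\C)$ and
$Y^\lambda=\{u\in Y;\ E_\ve(u)<\pi\lambda L\}$. We define continuous maps
$I:X\to Y$ and $R:Y\to X$ by
\[
Iv(z)=w(z)\,v(z/\rho),\qquad
Ru=\begin{cases}\bar wu&\text{in }\Omega,\\u_0&\text{in }\D\setminus\Omega.\end{cases}
\]
No group acts on $Y$. However, the composition $RIv(z)=v(z/\rho)$ is
equivariant.

Shrinking a map does not increase its potential energy, and the extensions by
$u_0$ cost a bounded amount. Multiplication by $w$ or $\bar w$ preserves the
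modulus, and changes $\|\nabla u\|_{L^2}$ by at most $C\|u\|_{L^2}$. So, on
maps of energy $O(L)$, both $I$ and $R$ increase the energy by at most
$O(\sqrt L)$. Consequently, for fixed $\lambda$ and $t>0$ and for small $\ve$,
\begin{equation}\label{inter}
I(X^\lambda)\subset Y^{\lambda+t},\qquad R(Y^\lambda)\subset X^{\lambda+t}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main} (i)]
Let $N=d+2q$, with $0\le q\le M$. Assume that $E_\ve$ has no critical value on
$Y$ in $[\pi(N-\eta)L,\pi(N+\eta)L]$. The functional is smooth and coercive,
and its gradient is a compact perturbation of the identity. Hence it satisfies
the Palais-Smale condition, and the gradient flow gives
\begin{equation}\label{acyclic}
H^*(Y^\beta,Y^\alpha)=0\qquad\text{for }N-\eta\le\alpha<\beta\le N+\eta.
\end{equation}
Set $t=\eta/(2q+3)$. For $0\le j\le q+1$, let
\[
\alpha_j=N-\eta+2jt,\qquad\beta_j=N+t+2jt,\qquad
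\mathcal P_j=(X^{\beta_j},X^{\alpha_j}).
\]
By \eqref{inter}, for $j\le q$ the equivariant map
$RI:\mathcal P_j\to\mathcal P_{j+1}$ factors through
$(Y^{\beta_j+t},Y^{\alpha_j+t})$. By \eqref{acyclic}, it is zero in ordinary
cohomology. By \eqref{gysin},
\[
(RI)^*H^k_{\so}(\mathcal P_{j+1})\subset e\cup H^{k-2}_{\so}(\mathcal P_j).
\]
Iterating, we find that $(RI)^{q+1}:\mathcal P_0\to\mathcal P_{q+1}$ is zero on
$H^{2q}_{\so}$.

Now $\alpha_{q+1}=N-t$, and Theorem \ref{index} gives $e^q=0$ on
$X^{\alpha_{q+1}}$. So the class $e^q$ of $X^{\beta_{q+1}}$ comes from
$H^{2q}_{\so}(\mathcal P_{q+1})$. Pulling it back by $(RI)^{q+1}$, we obtain
$e^q=0$ on $X^{\beta_0}=X^{N+t}$. This contradicts Theorem \ref{index}.
\end{proof}

\section{The lowest level carries $d$ critical points}\label{sbottom}

\begin{proof}[Proof of Theorem \ref{main} (ii)]
We follow the idea of \cite{AB2,ZZ}. We may assume that $d\ge2$. Let
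$\lambda=d+2\eta<d+2$. Let $\mathcal C$ be the space of the subsets of $\C$
with $d$ elements, and let $\sep(c)$ be the least distance between two points
of $c\in\mathcal C$.

\medskip\noindent
{\it Step 1.} A continuous map $\Psi:X^\lambda\to\mathcal C$.\\
We say that $c$ \emph{locates} $u$ if
$\|Ju-\sum_{z\in c}\delta_z\|<\sep(c)/100$. This is an open condition on $u$.
For small $\ve$, each $u\in X^\lambda$ is located by some $c$. Indeed, apply
Lemmas \ref{jac} and \ref{gap} with $N=d$, $K=K_0$ and $\Lambda=100(K+1)$. At
the resulting gap $s\ge\ve^\gamma$, the level equals $d$. So $d$ blocks have
charge one, and the others have charge zero. Take one point in each block of
charge one. The error is then at most $(K+1)s$, and the separation exceeds
$\Lambda s$.

Suppose that finitely many sets locate the same $u$, and let $c^0$ have the
largest separation $s_0$ among them. Testing with $(s_0/10-|\cdot-z|)^+$, for
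$z\in c^0$, we see that each of these sets has exactly one point in each of the
$d$ discs of center $z$ and radius $s_0/10$. Thus the sets are consistently
matched by nearest points, and their convex combinations belong to
$\mathcal C$. A locally finite partition of unity on $X^\lambda$ now defines
$\Psi$.

\medskip\noindent
{\it Step 2.} Conclusion.\\
Take $K=d$ and consider the $(d-1)$-dimensional torus
$\mathbb T=\{a;\ |a_j|=(j-1)/d\text{ for all }j\}$. By Lemma \ref{test} and
\eqref{inter}, the map $\Phi(a)=Iu^a$ sends $\mathbb T$ into $Y^{d+\eta/2}$.
The Jacobian of $R\Phi(a)$ is bounded in $L^1$ and is supported within $\ve$ of
the set $c(a)=\{\rho a_j/3\}$, with charge one near each point. So $c(a)$
locates $R\Phi(a)$. By Step 1, $\Psi R\Phi$ is homotopic to $a\mapsto c(a)$.
The latter map is injective on fundamental groups, because a nontrivial loop of
$\mathbb T$ is a pure braid in which some $a_j$ winds around $a_1=0$. Hence
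$\Phi:\mathbb T\to Y^{d+\eta}$ is injective on fundamental groups.

Assume that $Y^{d+\eta}$ contains fewer than $d$ critical points. By
Lusternik-Schnirelmann theory, $\mathbb T$ is covered by $d-1$ open sets on
each of which $\Phi$ is null-homotopic in $Y^{d+\eta}$. All the loops in these
sets are contractible in $\mathbb T$, so $H^1(\mathbb T)$ restricts to zero on
each of them. Then every product of $d-1$ classes of degree one vanishes on
$\mathbb T$, which is false. Finally, $Y^{d-\eta}$ is empty by \eqref{inter}
and Theorem \ref{index}.
\end{proof}

Since $\eta<1$, solutions associated with different levels are distinct. We
have thus found $d+M=d(d+1)/2$ solutions, and Theorem \ref{main} is proved.

\section{The list of levels is optimal}\label{sopt}

Here, and only here, we use the asymptotic description of solutions
(\cite[Chapter X]{BBH} for the convergence, \cite{CM1,CM2} for the energy). Let
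$\Omega$ be strictly starshaped, and let $u_n$ solve \eqref{GL} with
$\ve_n\to0$. Along a subsequence, there are distinct points $a_j\in\Omega$ and
nonzero integers $d_j$ of sum $d$ such that:
\begin{itemize}
\item $u_n$ converges, away from the $a_j$'s, to the canonical harmonic map
with these singularities and with boundary value $g$;
\item $(a_j)$ is a critical point of the associated renormalized energy $W$;
\item $E_{\ve_n}(u_n)/(\pi|\log\ve_n|)\to\sum d_j^2$.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{cor}]
Item (i) follows from the above and from Theorem \ref{main}, with $\eta\to0$.

If all the $d_j$'s are positive, then $\sum d_j^2$ either equals $d^2$ or is at
most $(d-1)^2+1$. There are $d-2$ levels strictly between these two numbers,
whence (ii).

When $\Omega=\D$ and $g(z)=z^d$, the renormalized energy is
\begin{align*}
W(a)&=-\pi\sum_{j\ne l}d_jd_l\log|a_j-a_l|-\pi\sum_{j,l}d_jd_l\log|1-\bar a_ja_l|\\
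&=-\pi\sum_{j\ne l}d_jd_l\log|a_j-a_l|
+\pi\sum_{k\ge1}\frac1k\Big|\sum_jd_ja_j^k\Big|^2;
\end{align*}
compare \cite[Section 4]{LM}. At a critical point, the derivative of
$t\mapsto W(ta)$ vanishes at $t=1$. This gives
\[
d^2-\sum_jd_j^2=2\sum_{k\ge1}\Big|\sum_jd_ja_j^k\Big|^2\ge0.
\]
Since $\sum d_j^2\in\{d,d+2,\ldots\}$, we obtain (iii).
\end{proof}

\begin{remark}
The optimality concerns the levels common to all the data of degree $d$. We do
not claim that $d(d+1)/2$ is the least possible number of solutions. Nor does
our argument identify the individual degrees $d_j$ at an intermediate level. It
would be interesting to know whether, for generic data, the level $d+2q$ is
always reached by $d+q$ vortices of degree $1$ and $q$ vortices of degree $-1$.
\end{remark}

\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}

We prove the form of the Jacobian estimate of Jerrard and Soner \cite{JS} used
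above. The notation is that of Section \ref{sdisc}.

\begin{lemma}\label{jac}
Fix $\lambda$ and $\gamma\in(0,1)$. There is $K_0$ such that, for small $\ve$
and every $u\in X^\lambda$, some $\mu\in\mathcal D_{K_0}$ satisfies
$\|Ju-\mu\|\le\ve^\gamma$.
\end{lemma}
\begin{proof}
By density, it suffices to obtain the error $\ve^\gamma/2$ for smooth $u$. By
\eqref{mm} and the coarea formula, $|u|$ has a regular value $t\in(1/2,3/4)$
whose level set has length at most $C\ve L$. So $\{|u|\le t\}$ is covered by
finitely many disjoint closed discs, each of which meets $\D$, and whose radii
add up to $r_0\le C\ve L$.

Let $r=\ve^{(1+\gamma)/2}$. We apply the ball growth lemma of Jerrard \cite{J}
and Sandier \cite{Sa} (see \cite[Chapter 4]{SS}) to the $\so$-valued map
$u/|u|$. It provides disjoint closed discs $B$ which cover the previous ones,
each containing one of them, with radii adding up to $r$, and such that
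\[
\pi\sum_B|d_B|\log\frac r{r_0}\le
\frac12\int_{(\cup B)\cap\{|u|>t\}}\Big|\nabla\frac u{|u|}\Big|^2,
\qquad d_B=\deg(u,\partial B).
\]
The right-hand side is $O(L)$, so $\sum|d_B|$ is bounded independently of
$\ve$. Choose $b_B\in B\cap\D$ and set $\mu=\sum d_B\delta_{b_B}$.

Let $\tilde u=u/\max(|u|,t)$. Then $J\tilde u$ is supported in the discs $B$,
gives charge $d_B$ to $B$, and has $L^1$ norm $O(L)$. Hence
$\|J\tilde u-\mu\|\le CrL$. On the other hand,
\[
\big|\Im(\bar u\nabla u)-\Im(\bar{\tilde u}\nabla\tilde u)\big|
\le C\big|1-|u|^2\big|\,|\nabla u|.
\]
An integration by parts and \eqref{mm} give $\|Ju-J\tilde u\|\le C\ve L$. The
sum of the two errors is $o(\ve^\gamma)$.
\end{proof}

\end{document}
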